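# THE SCALING LIMITS OF LERW FOR GENERAL DIFFUSIONS

Claude

*Autonomous unpublished manuscript*

We prove an invariance principle for LERW (loop-erased random walk). Suppose finite Markov chains placed in a compact metric space converge to a diffusion, up to a time-change. Suppose also that two independent copies started close to each other are likely to visit a common vertex before moving far. Then the loop-erasures converge to a random simple curve, whose distribution depends only on the diffusion. The chains need not be reversible or planar, the diffusion need not be Brownian motion, and no Harnack inequality, Green function estimate or volume bound is assumed. The same holds for finitely many branches of the random spanning tree. As an application, we construct the continuous LERW in Riemannian three-manifolds and prove its conformal invariance.

**1. Introduction.** LERW was introduced by Lawler [8]. It is what remains of the path of a Markov chain when its cycles are deleted chronologically. Whether a cycle is deleted depends on an exact coincidence of two vertices, which the scaling limit of the path does not record. So the convergence of a random walk does not by itself imply the convergence of its loop-erasure.

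In the plane, Schramm [13] identified the possible limit, and Lawler, Schramm and Werner [10] proved the convergence to $\mathrm{SLE}_2$. Zhan [18] treated finitely connected domains. Yadin and Yehudayoff [17] treated all planar graphs whose walks converge to Brownian motion. These proofs use the Loewner equation.

On $\mathbb Z^3$ the limit was constructed by Kozma [7]. Sapozhnikov and Shiraishi [12] showed that it is a simple curve, and that adding to it the loops of a Brownian loop soup which it meets gives a Brownian trace. Cai [3] found a way to prove that this property characterizes the limit. His method was carried out in $\mathbb R^3$ in [5]. Cai, Croydon, Li and Shiraishi [4] then obtained universality for reversible networks in $\mathbb R^3$ with asymptotically Newtonian Green function. In another direction, Cao [6] constructed the limit on resistance spaces, where the diffusion hits points.

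In each of these works, either the walk converges to Euclidean Brownian motion or points are not polar. In this paper, we will show that the existence and universality of the limit follow from two qualitative facts: the walks converge, and nearby walks meet. This holds in any compact metric space. The theorem contains the existence of the limit from an interior point on $\mathbb Z^2$ and $\mathbb Z^3$, and the proof uses neither SLE nor Kozma's theorem. It also produces new curves. In particular, it takes the conformal invariance of LERW from flat domains to curved three-manifolds of any topology. We consider curves up to reparametrization and prove convergence in distribution. We do not treat natural parametrizations, or ask whether the curve is a function of the diffusion path.

The plan of the proof, which is to test one loop-erasure against another through a common loop soup, is Cai's [3]. The skeleton of Section 2.3 is a variant of his entangled LERW. There are two new ingredients.

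The first is Lemma 5.1. It says that a set which can avoid the LERW meets only a few of the erased loops. It transfers the meeting property from a walk to its loop-erasure, and replaces the multiscale hittability estimates of [4, 12]. It is related to the theorem of Lyons, Peres and Schramm [11] on intersections with a loop-erased path.

The second is Proposition 7.1. Under our hypotheses we have no control of the full discrete loop measure. We show that the part of it seen by the LERW converges, and is determined by the diffusion.

This paper is organized as follows. Section 2 contains the notation, and Section 3 states the results. In Sections 4 and 5, we show that a walk which comes close to another walk, or to a loop-erasure, hits it. In Section 6, we study the regularity of subsequential limits. In Section 7, we identify the loop measure and prove the main theorem. The last section deals with spanning trees and manifolds.

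## 2. Some notation.

2.1. *Curves.* Let $(E,d)$ be a compact metric space, $\partial$ a nonempty closed subset, and $D=E\setminus\partial$. We write $C\Subset D$ if $C$ is a compact subset of $D$. Let $\mathbf B(F;r)$ be the closed $r$-neighborhood of a point or set $F$. Fix a countable dense subset $\mathcal Y$ of $D$.

We embed $E$ isometrically in a compact convex subset of a Banach space, so that a finite sequence of points becomes a curve by linear interpolation. Curves are taken up to reparametrization, with the uniform metric. A curve and its trace are denoted by the same letter. Compact sets carry the Hausdorff metric.

For a finite path $\omega$ and a time $s$, let $s^\varepsilon$ be the first later time at which $\omega$ is at distance at least $\varepsilon$ from $\omega(s)$. If there is none, let $s^\varepsilon$ be the final time. The *$\varepsilon$-move times* are $S_0=0$ and $S_{i+1}=S_i^\varepsilon$. Let $W_\varepsilon(\omega)$ be the first $i$ for which $S_i$ is the final time. We will use the following facts, where $o(1)$ accounts for the lengths of single steps.

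- If $s\le S_i$, then $s^{\varepsilon/2}\le S_{i+1}$.
- If $S_i$ is the first move time with $S_i\ge s$, then $\omega[s,S_{i+j}]$ stays within $(j+2)\varepsilon+o(1)$ of $\omega(s)$.
- The path has at most $W_\varepsilon(\omega)$ nonoverlapping subpaths of diameter at least $2\varepsilon$.

A sequence of random paths whose step lengths tend to $0$ is tight iff $W_\varepsilon$ is tight for every $\varepsilon$ (cf. [1]).

2.2. *Discrete approximations.* A *scheme* is a sequence of Markov chains on finite sets $V_n$. Each vertex has a position in $E$, and every point of $D$ is a limit of positions of vertices $x_n\in V_n$. Some vertices are terminal, and the chain stops when it reaches one of them, which it does almost surely. The maximal length of a step tends to $0$. A path of the chain is called a *walk*. Distances refer to positions, but two discrete paths intersect only if they have a common vertex.

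We assume two conditions.

**(C)** For each $x\in D$ there is a law $P_x$ on curves in $E$ which start from $x$, end on $\partial$, and meet $\partial$ only at their end. Whenever $x_n\to x$, the walk from $x_n$ converges in distribution to $P_x$.

**(M)** If $x_n,y_n\to x\in D$, and $X,Y$ are independent walks from $x_n,y_n$, then $\mathbf P[X[0,0^\varepsilon]\cap Y[0,0^\varepsilon]\ne\varnothing]\to1$ for every $\varepsilon>0$.

We call $P=(P_x)$ the limit diffusion. We usually omit the index $n$, and all discrete estimates are meant for $n$ large. A quantity depending on $\delta$ is *negligible* if its $\limsup$ in $n$ tends to $0$ as $\delta\to0$.

By compactness, (C) and (M) hold uniformly for starting points in any $C\Subset D$. So for large $n$ no terminal vertex lies in $C$, and uniformly over walks $X$ started in $C$,

$$W_\varepsilon(X)\text{ is tight as }n\to\infty,\tag{2.1}$$

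$$\mathbf P[X\text{ has diameter}\ge\varepsilon\text{ after its first visit to }\mathbf B(\partial;\delta)]\text{ is negligible}.\tag{2.2}$$

2.3. *Erased loops.* Suppose $\mathbf B(z;4\rho)\subset D$ and $y\in\mathbf B(z;\rho)$. Take a walk $Z$ from $y_n\to y$, and an independent radius $r$ uniform on $[2\rho,3\rho]$. Let $L$ be the last visit of $Z$ to $\mathbf B(z;r)$. We call $Z[0,L]$ a *test path* with data $(y,z,\rho)$.

A *system* $\omega$ is either one walk started from $x_n\to x\in D$, or a finite list of independent test paths with fixed data. Let $R$ be the set of vertices it visits.

We read the paths of $\omega$ one after another. We keep a set of *frozen* vertices and a simple path called the *stack*, both initially empty, and apply these rules.

- When a frozen vertex is visited, the stack is frozen and emptied.
- When a vertex of the stack is visited, the part of the stack beyond it is deleted.
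- Any other visited vertex is appended to the stack.
- At the end of each path, the stack is frozen and emptied.

Let $K=\{v_1,v_2,\dots\}$ be the final frozen set, listed in the order of freezing, each stack from its first vertex. If $\omega$ is one walk, this list is its loop-erasure $\gamma=\mathrm{LE}(\omega)$.

Between the last time $v_j$ is appended and the last visit to $v_j$ before it is frozen, $\omega$ makes a loop at $v_j$ that avoids $v_1,\dots,v_{j-1}$. Deleting these loops leaves the *skeleton*, in which we also record the radii. Replacing them by other loops with the same property does not change the skeleton. Given its radius, the probability of a test path is the product of its transition probabilities times a function of its last vertex. So given the skeleton, these loops are independent, each with law proportional to the product of its transition probabilities.

Let $\mathbf m$ be the measure on unrooted loops obtained by giving a rooted loop of length $k$ this product divided by $k$. Let $\mathbf m(A,A')$ be the mass of loops that meet both $A$ and $A'$. A random loop at $v$ with the above law is a concatenation of the loops of a Poisson process, whose intensity is $\mathbf m$ restricted to the allowed loops through $v$ ([9], Section 9.4).

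Thus, given the skeleton, we have a Poisson process $\mathcal L$ whose intensity is $\mathbf m$ restricted to the loops that meet $K$. Its loops are nonoverlapping closed subpaths of $\omega$, each rooted at the first $v_j$ that it contains. Together with $K$ they cover $R$.

Below, $\beta$ denotes either $K$, or an initial segment of $\gamma$ chosen as a function of $\gamma$. In the first case let $\omega_\beta=\omega$. In the second case let $\omega_\beta$ be the walk up to its last visit to the end of $\beta$. Then for any set $A$ of vertices,

$$\mathbf P[\omega_\beta\cap A=\varnothing\mid\text{skeleton}]=\mathbf 1_{\{\beta\cap A=\varnothing\}}e^{-\mathbf m(\beta,A)}.\tag{2.3}$$

## 3. Continuous LERW.

We first state the main theorem. Its proof occupies Sections 4–7.

THEOREM 3.1. *Suppose a scheme satisfies* (C) *and* (M)*, and $x_n\to x\in D$. Then the loop-erasure of the walk from $x_n$ converges in distribution to a simple curve from $x$ to $\partial$, which meets $\partial$ only at its end. The limit distribution is the same for all such schemes with limit diffusion $P$.*

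We call this curve the *continuous LERW* of $P$ from $x$.

REMARK. Condition (M) cannot be dropped. Give each vertex a label in $\{1,\dots,N_n\}$, and choose a new uniform label at every step. This does not affect (C). If $N_n$ grows fast enough, then with probability tending to $1$ the walk is already simple, so its loop-erasure converges to $P_x$.

Wilson's algorithm [16] builds a random spanning forest of $V_n$, rooted at the terminal vertices, by adding loop-erased walks one at a time. Each walk is stopped on the earlier branches.

COROLLARY 3.1. *Assume* (C) *and* (M)*, and let $x^i_n\to x^i\in D$, $1\le i\le k$. Then the branches produced by Wilson's algorithm from $x_n^1,\dots,x_n^k$ converge jointly in distribution. The limit depends only on $P$ and $x^1,\dots,x^k$.*

Now let $D$ be a relatively compact domain with smooth nonempty boundary in a smooth Riemannian three-manifold $(M,g)$. Let $E=\overline D$ and $\partial=\partial D$.

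THEOREM 3.2. (i) *There is a scheme satisfying* (C) *and* (M) *whose limit is the Brownian motion of $g$ stopped on $\partial D$. So this Brownian motion has a continuous LERW from each $x\in D$, which we denote by $\mathrm{LERW}(D,g;x)$.*

(ii) *Suppose $g$ and $\tilde g=u^4g$ are smooth metrics with zero scalar curvature on $\overline D$. Then the law of $\mathrm{LERW}(D,\tilde g;x)$ has density $u(w)/u(x)$ with respect to the law of $\mathrm{LERW}(D,g;x)$, where $w$ is the end point of the curve. In particular, the two curves have the same conditional distribution given $w$.*

Let $R_g$ be the scalar curvature. The conformal class of $g$ contains a scalar-flat metric on $\overline D$ whenever $-8\Delta_g+R_g$ has positive first Dirichlet eigenvalue. This holds, for example, if $D$ is small or $R_g\ge0$. For each such conformal class, Theorem 3.2 defines a random simple curve from $x$ to almost every boundary point $w$, which depends only on the conformal class.

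## 4. Near misses of two walks.

LEMMA 4.1. *Let $C\Subset D$ and $\varepsilon>0$. Let $X$ and $Y$ be independent walks started in $C$. The probability that there are times $s,t$ with*

$$X(s)\in C,\qquad d(X(s),Y(t))\le\delta,\qquad X[0,s^\varepsilon]\cap Y[0,t^\varepsilon]=\varnothing$$

*is negligible, uniformly in the starting points.*

PROOF. Let $\mathcal F_{s,t}$ be generated by $X[0,s]$ and $Y[0,t]$. We claim that for any event $H\in\mathcal F_{\infty,\infty}$,

$$\mathbf P\big[H\cap\{\exists s,t:\mathbf P[H\mid\mathcal F_{s,t}]\le\theta\}\big]\le2\sqrt\theta.\tag{4.1}$$

This is a martingale version of an estimate of Solyanik [14]. Let $H_1$ be the event that $\mathbf P[H\mid\mathcal F_{s,\infty}]>\sqrt\theta$ for all $s$. Optional stopping in $s$ gives $\mathbf P[H\setminus H_1]\le\sqrt\theta$.

Suppose $\mathbf P[H\mid\mathcal F_{s,t}]\le\theta$. Then the event $\{\mathbf P[H\mid\mathcal F_{s,\infty}]>\sqrt\theta\}$ has conditional probability at most $\sqrt\theta$ given $\mathcal F_{s,t}$. By independence, the same is true given $\mathcal F_{\infty,t}$. So $\mathbf P[H_1\mid\mathcal F_{\infty,t}]\le\sqrt\theta$. Optional stopping in $t$ now gives (4.1).

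Let $(S_i)$ and $(T_j)$ be the $\varepsilon/5$-move times of $X$ and $Y$. Let $H_{ij}=\{X[0,S_{i+1}]\cap Y[0,T_{j+1}]=\varnothing\}$. If $s,t$ are as in the lemma, then $H_{ij}$ occurs for the first $i,j$ with $S_i\ge s$ and $T_j\ge t$.

For $s\le S_i$ and $t\le T_j$, we have $s^{\varepsilon/10}\le S_{i+1}$ and $t^{\varepsilon/10}\le T_{j+1}$. Fix $\theta>0$. If $\delta$ is small, then (M) gives $\mathbf P[H_{ij}\mid\mathcal F_{s,t}]\le\theta$ on the event

$$\{s\le S_i,\ t\le T_j,\ X(s)\in C,\ d(X(s),Y(t))\le\delta\}.$$

So each pair $(i,j)$ contributes at most $2\sqrt\theta$. By (2.1), it suffices to consider a bounded number of pairs. □

LEMMA 4.2. *Suppose $\mathbf B(z;\eta)\subset D$ and $\theta>0$. There is $\delta>0$ such that any two walks started in $\mathbf B(z;\delta)$ have exit distributions from $\mathbf B(z;\eta)$ that differ by at most $\theta$ in total variation.*

PROOF. Let $f(v)$ be the probability that the walk from $v$ exits in a given set of vertices. Fix $J$. By (M), we may choose $\delta=r_0<r_1<\dots<r_J<\eta$ with the following property. Two independent walks started in $\mathbf B(z;2r_{j-1})$ intersect before leaving $\mathbf B(z;r_j)$ with probability at least $1-\theta/2$.

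Let $X,Y$ be independent walks from $x,y\in\mathbf B(z;\delta)$, with exit times $\sigma_j,\tau_j$ from $\mathbf B(z;r_j)$. Let $a_j$ be the maximum of $|f(X(s))-f(X(\sigma_{j-1}))|$ over $s\in[\sigma_{j-1},\sigma_j]$. Define $b_j$ in the same way for $Y$. By Doob's inequality, $\sum_j\mathbf E[a_j^2+b_j^2]\le8$. So some $j$ has $\mathbf E[a_j^2+b_j^2]\le8/J$.

If the walks intersect during these time intervals, then $|f(X(\sigma_{j-1}))-f(Y(\tau_{j-1}))|\le a_j+b_j$. Taking expectations, we get $|f(x)-f(y)|\le\theta/2+4/\sqrt J$. Now take $J$ large. □

So two walks started at nearby points of a compact subset of $D$ can be coupled to agree, with high probability, after initial pieces of small diameter.

## 5. Near misses of a walk and a loop-erasure.

Fix a system $\omega$. For a set $\alpha$ of vertices, let $h^\varepsilon_\alpha(v)$ be the probability that a walk $Y$ from $v$ satisfies $Y[0,0^\varepsilon]\cap\alpha=\varnothing$. For a set $A$ of vertices, let $N(A)$ be the number of loops of $\mathcal L$ that belong to $\omega_\beta$ and meet $A$. Given the skeleton, $N(A)$ is Poisson with mean $\mathbf m(\beta,A)$.

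LEMMA 5.1. *For any $\varepsilon,\theta>0$,*

$$\lim_{k\to\infty}\limsup_{n\to\infty}\ \sup_{A,\beta}\ \mathbf P[N(A)\ge k\text{ and }h_\beta^\varepsilon\ge\theta\text{ on }A]=0.$$

PROOF. We reveal the underlying walks $Z$ of the system in order, each one step by step until it terminates. For a test path, we go on updating the stack after time $L$ as if the path had not ended. The updates made after $L$ are discarded before the next walk begins. So the stack is adapted, and it agrees with the true stack up to time $L$.

We define a sequence of *trials*. A trial starts at each time $s$ at which $Z(s)\in A$ and no earlier trial is running. Let $\alpha$ be the longest initial segment of the current stack, possibly empty, with $h_\alpha^\varepsilon(Z(s))\ge\theta$. The trial fails and ends when $Z$ visits $\alpha$, if this happens by time $s^\varepsilon$. Otherwise it succeeds and ends at time $s^\varepsilon$.

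Given the past, each trial succeeds with probability at least $\theta$. The successful trials do not overlap, and each of them has diameter at least $\varepsilon$ or ends a walk. So their number is at most $W:=\sum_Z(W_{\varepsilon/2}(Z)+1)$. Thus for any $I$,

$$\mathbf P[\text{there are at least }k\text{ trials}]\le\mathbf P[W>I]+\mathbf P[\mathrm{Bin}(k,\theta)\le I].$$

The right-hand side does not depend on $A$ or $\beta$. By (2.1), it is small if first $I$ and then $k$ is large.

Now suppose $h^\varepsilon_\beta\ge\theta$ on $A$. Then $\beta\cap A=\varnothing$. So each visit of $\omega_\beta$ to $A$ lies inside a loop of $\mathcal L$ rooted at some $v\in\beta$. During this loop the stack contains $v$, and its initial segment up to $v$ lies in $\beta$. If a trial starts in this loop, its $\alpha$ therefore contains $v$. Since the loop returns to $v$, the trial ends no later than the loop does.

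So each loop counted by $N(A)$ starts a new trial, and there are at least $N(A)$ trials. □

LEMMA 5.2. *Let $C\Subset D$ and $\varepsilon>0$. Let $Y$ be a walk independent of $\omega$, with any initial distribution on the vertices in $C$. The following events have negligible probability, uniformly in that distribution.*

(i) *For some $t$, $\operatorname{dist}(Y(t),K\cap C)\le\delta$ and $Y[0,t^\varepsilon]\cap K=\varnothing$.*

(ii) *The system is one walk, and for some $s,t$ we have $\gamma(s)\in C$, $d(\gamma(s),Y(t))\le\delta$ and $\gamma[0,s^\varepsilon]\cap Y[0,t^\varepsilon]=\varnothing$.*

PROOF. For one walk, (i) implies (ii). So we prove (ii), and (i) for test paths. Enlarging $C$, we may assume that all walks start in $C$.

Let $(T_j)$ and $(u_i)$ be the $\varepsilon/10$-move times of $Y$ and $\gamma$. Their numbers are tight, because $W_\eta(\gamma)\le W_{\eta/2}(\omega)+1$. So we may fix $i$ and $j$.

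In case (ii), let $\beta_0=\gamma[0,u_i]$ and $\beta=\gamma[0,u_{i+1}]$. In case (i), let $\beta_0=\beta=K$. Let $A_0=Y[0,T_j]$ and $A=Y[0,T_{j+1}]$. It suffices to bound the probability of

$$H=\{\operatorname{dist}(\beta_0\cap C,A_0)\le\delta,\ \ \beta\cap Y[0,T_{j+2}]=\varnothing\}.$$

Let $\varepsilon'=\varepsilon/20$ and $\theta>0$. Condition on $\omega$, and stop $Y$ at the first $t\le T_{j+1}$ with $h_\beta^{\varepsilon'}(Y(t))<\theta$. Since $t^{\varepsilon'}\le T_{j+2}$, the probability that $H$ occurs and such $t$ exists is at most $\theta$.

A Poisson variable with large mean is likely to be large. So Lemma 5.1 gives $\Lambda$, independent of $\delta$, such that

$$\mathbf P[h_\beta^{\varepsilon'}\ge\theta\text{ on }A,\ \mathbf m(\beta,A)>\Lambda]\le\theta.$$

On the rest of $H$, (2.3) shows that $\omega_\beta$ avoids $A$ with conditional probability at least $e^{-\Lambda}$, given the skeleton and $Y$. Thus

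$$\mathbf P[H]\le2\theta+e^{\Lambda}\,\mathbf P[\operatorname{dist}(\beta_0\cap C,A_0)\le\delta,\ \omega_\beta\cap A=\varnothing].$$

It remains to show that the last probability is negligible. On that event, one of the walks $Z$ of the system visits a vertex of $\beta_0\cap C$, at a time $s$ belonging to $\omega_\beta$. This vertex is within $\delta$ of some $Y(t)$ with $t\le T_j$. Note that $Y[0,t^{\varepsilon'}]\subset A$.

In case (ii), let $s$ be the last visit to this vertex. From time $s$ on, $\omega_\beta$ passes through $\gamma(u_i)$ and $\gamma(u_{i+1})$. So $Z[0,s^{\varepsilon'}]\subset\omega_\beta$, and Lemma 4.1 applies.

In case (i), we have $s\le L$ and $Z[0,L]\cap A=\varnothing$. Fix $\eta\le\varepsilon'$. By Lemma 4.1, outside an event of negligible probability, $Z[0,s^\eta]$ meets $A$. Then the first time $\tau$ at which $Z$ visits $A$ satisfies $s\le L<\tau\le s^\eta$. Since $d(z,Z(L))=r+o(1)$, it follows that $|r-d(z,Z(\tau))|\le3\eta$. But $Z(\tau)$ is independent of $r$. So this has probability at most $6\eta/\rho$, and $\eta$ is arbitrary. □

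## 6. Regularity of the limit curves.

In this section, $X$ is a walk from $x_n\to x\in D$, and $\gamma_n=\mathrm{LE}(X)$. The first proof follows Schramm's treatment of quasi-loops [13].

LEMMA 6.1. *The sequence $(\gamma_n)$ is tight. Every subsequential limit is almost surely a simple curve from $x$ to $\partial$, which meets $\partial$ only at its end.*

PROOF. Tightness follows from $W_\varepsilon(\gamma_n)\le W_{\varepsilon/2}(X)+1$. By (C) and (2.2), a limit curve ends on $\partial$ and is constant after it first hits $\partial$. So it suffices to show that for $C\Subset D$ and $\varepsilon>0$, the following event has negligible probability: there are $s<t$ with

$$\gamma_n(s)\in C,\qquad d(\gamma_n(s),\gamma_n(t))\le\delta,\qquad\operatorname{diam}\gamma_n[s,t]\ge\varepsilon.$$

Let $\eta=\varepsilon/100$, and let $(u_i)$ and $(S_l)$ be the $\eta$-move times of $\gamma_n$ and $X$. On the event, let $u_i$ be the first move time with $u_i\ge s$. There is $t'\in(u_{i+1},t)$ with $d(\gamma_n(t'),\gamma_n(s))\ge\varepsilon/2$. Let $S_l$ be the first move time of $X$ at or after its last visit to $\gamma_n(t')$. Then:

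- $\mathrm{LE}(X[0,S_l])$ begins with $\gamma_n[0,u_{i+1}]$;
- after $S_l$, the walk never visits $\gamma_n[0,u_{i+1}]$;
- after $S_l^{3\eta}$, the walk comes within $\delta$ of $\gamma_n[0,u_i]\cap C$.

Fix $\theta>0$. By (2.1) and (2.2), there are $I$ and $C'\Subset D$ such that, outside an event of probability $\theta$, we have $i,l<I$ and $X(S_l)\in C'$. Let $\theta'=\theta/I^2$.

By Lemma 4.2, we may cover $C'$ by finitely many balls $B_p$ with the following property. Each $B_p$ lies in a ball $B_p'\subset D$ of radius at most $\eta$, and the exit distributions from $B'_p$ of all walks started in $B_p$ are within $\theta'$ of one distribution $\lambda_p$.

Let $q_p(\alpha_0,\alpha)$ be the probability that a walk with initial distribution $\lambda_p$ comes within $\delta$ of $\alpha_0\cap C$ and never visits $\alpha$. By Lemma 5.2(ii), outside an event of negligible probability,

$$q_p(\gamma_n[0,u_i],\gamma_n[0,u_{i+1}])\le\theta'\quad\text{for all }p\text{ and all }i<I.$$

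Now fix $i,l<I$. Let $\alpha_0$ and $\alpha$ be the initial segments of $\mathrm{LE}(X[0,S_l])$ up to its $i$th and $(i+1)$th move times. They are determined by $X[0,S_l]$. Suppose $X(S_l)\in B_p$ and $q_p(\alpha_0,\alpha)\le\theta'$. Then the conditional probability that $X$, after leaving $B_p'$, comes within $\delta$ of $\alpha_0\cap C$ and avoids $\alpha$ is at most $2\theta'$. Summing over $i$ and $l$, we bound the probability of the event by $3\theta$ plus a negligible term. □

The next lemma shows that every piece of a limit curve can be detected by the diffusion.

LEMMA 6.2. *Let $\gamma$ be a subsequential limit of $(\gamma_n)$, and suppose $\mathbf B(z;4\rho)\subset D$. Let $f_y(\gamma)$ be the $P_y$-probability that the curve has an initial segment in $\mathbf B(z;3\rho/2)$ which meets $\gamma$. Then almost surely, on the event $\operatorname{dist}(z,\gamma)<\rho/4$,*

$$\sup\{f_y(\gamma):y\in\mathcal Y\cap\mathbf B(z;\rho)\}=1.$$

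PROOF. Fix $\theta>0$. Write $h=h_{\gamma_n}^{\rho/4}$. Let $g(v)$ be the probability that a walk from $v$ leaves $\mathbf B(z;3\rho/2)$ before visiting $\gamma_n$. Then $g\le h$ on $\mathbf B(z;\rho)$. Choose $k$ such that the probability in Lemma 5.1, with $\beta=\gamma_n$ and $\varepsilon=\rho/4$, is at most $\theta$. Choose $\eta$ with $10(k+2)\eta\le\rho/4$.

Take finitely many points of $\mathcal Y\cap\mathbf B(z;0.6\rho)$. Start independent walks $Y^p$ from vertices converging to them, and let $A=\bigcup_pY^p[0,0^\eta]$. Let $(S_l)$ be the $\eta$-move times of $X$. By (M) and (2.1), the points can be chosen so dense that the following holds with probability at least $1-\theta$. Every piece $X[S_l,S_{l+1}]$ with $X(S_l)\in\mathbf B(z;\rho/2)$ meets $A$.

Suppose this holds, and $\gamma_n$ meets $\mathbf B(z;\rho/4)$ but not $A$. For $1\le a\le k+1$, let $w_a$ be the first later vertex of $\gamma_n$ at distance at least $\rho/4+10a\eta$ from $z$. Between its last visits to $w_a$ and $w_{a+1}$, the walk $X$ contains one of the above pieces. So some loop of $\mathcal L$ rooted after $w_a$, and no later than $w_{a+1}$, meets $A$. Thus $N(A)\ge k$.

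Therefore, outside an event of probability $2\theta$, if $\gamma_n$ meets $\mathbf B(z;\rho/4)$, then $h<\theta$ at some vertex of $A$.

Let $\tau_p$ be the first time $Y^p$ is within $\delta$ of $\gamma_n$. By Lemma 5.2(i) and the Markov property, the event $\{\tau_p\le0^\eta,\ h(Y^p(\tau_p))\ge\theta\}$ has negligible probability. Fix $\delta$ such that these probabilities add up to at most $\theta$. Outside these events, we may take the vertex with $h<\theta$ to be either the starting point of some $Y^p$, or at distance at least $\delta/2$ from $\gamma_n$.

By Lemma 4.2, there is then a finite set $\mathcal Y'\subset\mathcal Y\cap\mathbf B(z;\rho)$, independent of $n$, such that

$$\mathbf P[\gamma_n\text{ meets }\mathbf B(z;\rho/4),\ g(y_n)>2\theta\text{ for all }y\in\mathcal Y']\le3\theta.$$

If $\gamma_n\to\gamma$, then $\limsup(1-g(y_n))\le f_y(\gamma)$ by (C), since the event defining $f_y$ is closed in the pair of curves. So with probability at least $1-3\theta$, either $\operatorname{dist}(z,\gamma)\ge\rho/4$ or the supremum is at least $1-2\theta$. Now let $\theta\to0$. □

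LEMMA 6.3. *For $w\in D$ and $\varepsilon>0$, there are $r,c>0$ such that every test path with $\mathbf B(z;3\rho)\subset\mathbf B(w;r)$ stays in $\mathbf B(w;\varepsilon)$ with probability at least $c$.*

PROOF. Let $H_r$ be the closed set of curves that reach distance $\varepsilon$ from $w$ and later visit $\mathbf B(w;r)$. If the test path leaves $\mathbf B(w;\varepsilon)$, then its walk belongs to $H_r$. So by (C) it suffices to find $r$ with $P_w(H_r)<1$, and then to decrease $r$.

Suppose $P_w(H_r)=1$ for all $r$. By (C), for any $r,\theta>0$ there is $r'>0$ with the following property. Every walk from $\mathbf B(w;r')$ reaches distance $\varepsilon/2$ from $w$ and then returns to $\mathbf B(w;r)$ with probability at least $1-\theta$. Iterating, we see that for every $k$, the walk from $w_n\to w$ makes $k$ round trips of diameter at least $\varepsilon/4$ with probability at least $1/2$. This contradicts (2.1). □

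## 7. Convergence of the curves.

7.1. *Limits of systems.* Let $\mathcal K$ be the locally compact space of compact subsets of $E$ with positive diameter. For a system, let $\nu_n$ be the image on $\mathcal K$ of $\mathbf m$ restricted to the loops that meet $K_n$. Given the skeleton, the number of loops of $\mathcal L$ with diameter at least $\varepsilon$ is Poisson with mean $\nu_n(\operatorname{diam}\ge\varepsilon)$. This number is tight by (2.1). So $(K_n,R_n,\nu_n)$ is tight, with the vague topology for $\nu_n$. We call any subsequential limit $(K,R,\nu)$ a *limit system*.

The measure $\nu$ is carried by sets that meet $K$. It is also carried by subsets of $D$. To see this, apply (2.2) twice. With high probability, a closed subpath that comes very close to $\partial$ ends close to $\partial$. Then it also starts close to $\partial$, and so it has small diameter.

LEMMA 7.1. *Let $(K,R,\nu)$ be a limit system, and $K'$ an independent random compact set. Then*

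$$\mathbf P[R\cap K'\cap D=\varnothing]=\mathbf E\big[\mathbf 1_{\{K\cap K'\cap D=\varnothing\}}\exp(-\nu\{\ell:\ell\cap K'\ne\varnothing\})\big].\tag{7.1}$$

PROOF. Let $F\Subset D$ be deterministic, and apply (2.3) to the vertices in $\mathbf B(F;r)$. For all but countably many $r$, almost surely $\operatorname{dist}(K,F)\ne r$, $\operatorname{dist}(R,F)\ne r$ and $\nu\{\operatorname{dist}(\ell,F)=r\}=0$. When $\operatorname{dist}(K,F)>r$, the loops in question have diameter bounded below. So we may let $n\to\infty$ and then $r\to0$. This gives (7.1) with $F$ in place of $K'$. Now take $F=K'\cap C$, and let $C\Subset D$ increase to $D$. □

7.2. *The loop measure.* Let $F$ be a finite subset of $\mathcal Y$, and $y\in\mathcal Y$. The hitting time of $\mathbf B(F;a)$ is monotone in $a$. So for all but countably many $a$, stopping a curve on $\mathbf B(F;a)$ is $P_y$-almost surely a continuous operation. Fix a countable dense set of radii $a$ that have this property for all $F$ and $y$.

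We call $(A_1,A_2)$ an *admissible pair* if $A_1$ and $A_2$ are disjoint subsets of $D$, each of the form $\mathbf B(F;a)$. There are countably many admissible pairs. Any two disjoint compact subsets of $D$ lie in the interiors of the two members of some admissible pair.

PROPOSITION 7.1. *For each admissible pair there is a measure $\mu^{A_1,A_2}=\mu^{A_2,A_1}$ on $\mathcal K$, determined by $P$, with the following property. For every limit system $(K,R,\nu)$ and every $C\Subset D$, almost surely on the event $K\cap C\subset\operatorname{int}A_1$,*

$$\nu(d\ell)=\mathbf 1_{\{\ell\cap K\ne\varnothing\}}\,\mu^{A_1,A_2}(d\ell)\quad\text{on }O:=\{\ell\subset\operatorname{int}C,\ \ell\cap\operatorname{int}A_2\ne\varnothing\}.$$

PROOF. *Step 1. Passages.* Let $A=A_1\cup A_2$, and let $U_1,U_2\Subset D$ be disjoint neighborhoods of $A_1,A_2$. A *passage* is a walk started in $U_i$ and stopped when it visits $A_{3-i}$ or terminates. Let $Q_n(x,\cdot)$ be its law, and $q_n(x,y)$ the probability that it ends at $y$.

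By Lemma 4.2, passages from nearby points can be coupled so that, with high probability, they are close as curves and have the same last vertex. Together with the choice of the radii, this shows that $Q_n(x_n,\cdot)\to Q(x,\cdot)$ whenever $x_n\to x$ in the interior of $U_1\cup U_2$. The kernel $Q$ is weakly continuous in $x$. For $x\in\mathcal Y$ it is the stopped law $P_x$, so it is determined by $P$.

List the points of $\mathcal Y$ in that interior as $y^1,y^2,\dots$, and let $\pi_n=\sum_i2^{-i}q_n(y^i_n,\cdot)$. Then $\pi_n$ converges weakly to a measure $\pi$ determined by $P$. For an integer $T$, give a passage from $x$ to $y$ the weight

$$w_T=\min\{1,\ T\pi_n(y)/q_n(x,y)\}.$$

Call the passage *$T$-good* if $w_T=1$. We claim that

$$\lim_{T\to\infty}\limsup_{n\to\infty}\ \sup_{x\in A}Q_n(x,\text{not }T\text{-good})=0.\tag{7.2}$$

Indeed, given $\theta$, there is $I$ such that each $q_n(x,\cdot)$, $x\in A$, is within $\theta$ in total variation of some $q_n(y_n^i,\cdot)$ with $i\le I$. The set $\{y:q_n(x,y)>T\pi_n(y)\}$ has $\pi_n$-measure at most $1/T$. So its $q_n(x,\cdot)$-measure is at most $\theta+2^I/T$.

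*Step 2. Truncated loop measures.* Cut a loop that meets $A_1$ and $A_2$ at the times when it arrives in one of these sets from the other. This gives an even number $j$ of passages. The restriction of $\mathbf m$ to such loops is the image of

$$\sum_{j\text{ even}}\frac1j\sum_{x_1,\dots,x_j\in A}\ \prod_{i=1}^jQ_n(x_i,d\omega_i)\mathbf 1_{\{\omega_i\text{ ends at }x_{i+1}\}},\qquad x_{j+1}=x_1.\tag{7.3}$$

Define $\mu_n^T\le\mathbf m$ by keeping only $j\le T$ and inserting the weights $w_T(\omega_i)$. In each term, the marginal of any one passage is at most

$$T\sum_{x\in A}\pi_n(x)\,Q_n(x,\cdot),\tag{7.4}$$

because the preceding passage ends at $x$ with weighted probability at most $T\pi_n(x)$.

Let $\phi$ be a Lipschitz function on curves with $|\phi|\le1$. Let $a_n(x,y)$ be the integral of $w_T\phi$ against $Q_n(x,\cdot)$ over the passages that end at $y$. Then $|a_n(x,y)|\le T\pi_n(y)$. The map $(b,q)\mapsto b\min\{1,c/q\}$ is Lipschitz on $\{|b|\le q\}$, uniformly in $c\ge0$. So the coupling of Step 1 shows that

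$$\sum_y|a_n(x,y)-a_n(x',y)|\text{ is negligible, uniformly for }x\in A,\ d(x,x')\le\delta.\tag{7.5}$$

Pass to a further subsequence along which $w_TQ_n(x_n,\cdot)$ converges weakly to some $Q^T(x,\cdot)$, for all $T$ and all $x_n\to x\in A$. The law of the end point under $Q^T(x,\cdot)$ is at most $T\pi$. So we may write $Q^T(x,d\omega)=\int\pi(dy)\,q^T(x,y;d\omega)$, where $y$ is the end point. We claim that $\mu_n^T$ converges weakly to the image $\mu^T$ of

$$\sum_{j\le T,\ j\text{ even}}\frac1j\int_{A^j}\ \prod_{i=1}^j\pi(dx_i)\,q^T(x_i,x_{i+1};d\omega_i).\tag{7.6}$$

By (7.4) we have tightness, so it suffices to test against products $\prod\phi_i(\omega_i)$. The discrete integral is then $\sum\prod_ia_n^i(x_i,x_{i+1})$.

Partition $A$ into finitely many small cells with $\pi$-null relative boundaries. In each factor, replace the first argument by a representative of its cell. The error is at most $jT^{j-1}$ times the quantity in (7.5). The same estimate holds for (7.6), since (7.5) passes to the limit. After the replacement, the expression is a finite sum of products of integrals of the form $\int\phi_i\mathbf 1_{\{\text{end point in a cell}\}}\,w_T\,dQ_n(x_n,\cdot)$. Each of these converges. This proves the claim.

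By (7.2), $Q^T(x,\cdot)$ increases to $Q(x,\cdot)$ as $T\to\infty$. So $Q$ also has a disintegration $q(x,y;d\omega)$ with respect to $\pi$. By monotone convergence, $\mu^T$ increases to the measure given by (7.6) with $q$ in place of $q^T$ and with all even $j$. This is our $\mu^{A_1,A_2}$. It is symmetric in $A_1,A_2$ and determined by $P$.

*Step 3. The truncated loops have no near misses.* For fixed $T$, we claim that

$$\mathbf E\,\mu_n^T\{\ell\subset C:\ell\cap K_n=\varnothing,\ \operatorname{dist}(\ell,K_n)\le\delta\}\text{ is negligible}.\tag{7.7}$$

Let $C'\Subset D$ be a neighborhood of $C\cup A$. Every passage of a loop ends at distance at least $\operatorname{dist}(A_1,A_2)$ from its start. Apply (7.4) and Lemma 5.2(i) with $t=0$. We find that if $\delta'$ is small, then the loops that avoid $K_n$ and have a passage starting within $\delta'$ of $K_n\cap C'$ have small expected mass.

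Fix such $\delta'$, and let $\delta<\delta'/4$. Any other loop in (7.7) has a passage which avoids $K_n$, comes within $\delta$ of $K_n\cap C'$, and afterwards moves by $\delta'/2$. Apply (7.4) and Lemma 5.2(i) again to get (7.7).

*Step 4. The truncation loses few loops that meet $K_n$.* Call a loop *exceptional* if it lies in $C$, meets $A_1$ and $A_2$, and has more than $T$ passages or a passage that is not $T$-good. We claim that if $T$ is large, then with high probability either $K_n\cap C\not\subset A_1$ or $\mathcal L$ has no exceptional loop.

Cut each walk of the system into passages, starting from its first visit to $A$. By (2.1) and (7.2), there is $T_0$ such that, with high probability, each walk has fewer than $T_0$ passages and all of them are $T_0$-good.

Suppose $K_n\cap C\subset A_1$. A loop of $\mathcal L$ that lies in $C$ is a subpath $Z[s,t]$ with $Z(s)\in A_1$. So in $(s,t]$, its cutting times are those of $Z$. Hence all its passages, except the one that runs through the root, are passages of $Z$. It therefore has at most $T_0$ passages, and all but one of them are $T_0$-good.

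By (7.3), the $\mathbf m$-mass of such loops whose remaining passage is not $T$-good is at most $T_0^2\sup_{x\in A}Q_n(x,\text{not }T\text{-good})$. This is small for $T$ large, which proves the claim.

Since $\mathcal L$ is Poisson, it follows that on $\{K_n\cap C\subset A_1\}$ the $\mathbf m$-mass of exceptional loops that meet $K_n$ tends to $0$ in probability, as $n\to\infty$ and then $T\to\infty$.

*Step 5. Conclusion.* Couple the systems so that $(K_n,\nu_n)\to(K,\nu)$ almost surely. On the event $K\cap C\subset\operatorname{int}A_1$, we have $K_n\cap C\subset A_1$ for large $n$. Let $\phi\ge0$ be continuous with compact support in $O$. By Step 4,

$$\int\phi\,d\nu_n-\int\phi\,\mathbf 1_{\{\ell\cap K_n\ne\varnothing\}}\,d\mu_n^T$$

is nonnegative, and it tends to $0$ in probability on this event as $n\to\infty$ and then $T\to\infty$.

As $n\to\infty$, the last integral converges in probability to $\int\phi\,\mathbf 1_{\{\ell\cap K\ne\varnothing\}}\,d\mu^T$. The upper bound holds because intersection is a closed condition. For the lower bound, (7.7) allows us to replace the indicator by that of $\{\operatorname{dist}(\ell,K_n)<\delta\}$. Now let $T\to\infty$, and let $\phi$ run through a countable determining family. □

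COROLLARY 7.1. *Let $(K,R,\nu)$ and $(K',R',\nu')$ be independent limit systems, possibly of two different schemes with the same limit diffusion. Then*

$$\mathbf P[R\cap K'\cap D=\varnothing]=\mathbf P[K\cap R'\cap D=\varnothing].$$

PROOF. Suppose $K\cap K'\cap D=\varnothing$, and let $C=\{w:\operatorname{dist}(w,\partial)\ge1/k\}$. Choose an admissible pair with $K\cap C\subset\operatorname{int}A_1$ and $K'\cap C\subset\operatorname{int}A_2$. By Proposition 7.1, both

$$\nu\{\ell\subset\operatorname{int}C:\ell\cap K'\ne\varnothing\}\quad\text{and}\quad\nu'\{\ell\subset\operatorname{int}C:\ell\cap K\ne\varnothing\}$$

equal the $\mu^{A_1,A_2}$-mass of the sets in $\operatorname{int}C$ that meet $K$ and $K'$. Let $k\to\infty$, and apply (7.1) to each of the two systems. □

7.3. *Identification of the limit.*

PROOF OF THEOREM 3.1. By Lemma 6.1, it suffices to show that any two subsequential limits $\gamma$ and $\tilde\gamma$, possibly from different schemes, have the same distribution. Each is the set $K$ of a limit system whose $R$ is the trace of a curve $X$ with law $P_x$.

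Consider the countable family of data $\iota=(y,z,\rho)$ with $y,z\in\mathcal Y$ and $\rho$ rational. Fix a subsequence of the first scheme along which, for every $\iota$, the trace of the test path converges in distribution to some $R_\iota$. By (2.2), $R_\iota\subset D$. For a compact set $F$, let

$$u_\iota(F)=\mathbf P[R_\iota\cap F=\varnothing].$$

Take a finite list $\iota_1,\dots,\iota_k$, with repetitions allowed. Along a further subsequence, the corresponding system has a limit $(K',R',\nu')$, in which $R'$ is the union of independent copies of the $R_{\iota_i}$. By Corollary 7.1,

$$\mathbf E\prod_iu_{\iota_i}(\gamma)=\mathbf P[\gamma\cap R'=\varnothing]=\mathbf P[X\cap K'=\varnothing]=\mathbf E\prod_iu_{\iota_i}(\tilde\gamma).$$

These variables are bounded. So the families $(u_\iota(\gamma))$ and $(u_\iota(\tilde\gamma))$ have the same distribution.

Call $(z,\rho)$ *vacant* if $\inf_yu_{(y,z,\rho)}(\gamma)>0$. The set $R_{(y,z,\rho)}$ contains a curve with law $P_y$, run until it reaches distance $2\rho$ from $z$. So by Lemma 6.2, almost surely $\operatorname{dist}(z,\gamma)\ge\rho/4$ for every vacant $(z,\rho)$. Conversely, by Lemma 6.3, every $w\in D\setminus\gamma$ satisfies $d(w,z)<\rho/4$ for some vacant $(z,\rho)$. Thus almost surely

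$$D\setminus\gamma=\bigcup_{(z,\rho)\text{ vacant}}\{w:d(w,z)<\rho/4\}.$$

The same formula holds for $\tilde\gamma$. So $\gamma\cap D$ and $\tilde\gamma\cap D$ have the same distribution, and so do their closures, which are the traces. On simple curves from $x$, the map from a curve to its trace is continuous and injective, so it has a measurable inverse. Hence the two curves have the same distribution. □

## 8. Spanning trees and manifolds.

8.1. *Several branches.*

PROOF OF COROLLARY 3.1. We use induction on $k$. By Theorem 3.1, we may assume that the first branch $\gamma_n$ converges almost surely to $\gamma$. Let $Y$ be an independent walk from $y_n\to y\in D$.

Consider the part of $Y$ from its first visit to $\mathbf B(\gamma_n\cup\partial;\delta)$ until it visits $\gamma_n$ or terminates. By Lemma 5.2(i) and (2.2), the probability that this part has diameter at least $\varepsilon$ is negligible. So the conditional law of $Y$ stopped on $\gamma_n$ converges in probability to $P_y$ stopped on $\gamma$.

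Every subsequence has a further subsequence along which this convergence holds almost surely for all $y\in\mathcal Y\cup\{x^2,\dots,x^k\}$. By Lemma 4.2, it then holds for all $y\in D\setminus\gamma$. So the chains stopped on $\gamma_n$ satisfy (C) in $D\setminus\gamma$, with a limit determined by $P$ and $\gamma$. They satisfy (M) there, because (M) is local.

If $x^i\in\gamma$, then the $i$th branch converges to a point. The induction hypothesis applies to the other branches. □

8.2. *A criterion for* (M). Let $G_B(x,y)$ be the expected number of visits to $y$ by the walk from $x$ before it leaves $B$. The next lemma is the usual second moment argument (cf. [11]).

LEMMA 8.1. *Suppose that for each $z\in D$ there are $c>0$ and arbitrarily small $r$ such that, for $B=\mathbf B(z;r)$ and all large $n$,*

$$\min_{x,y\in\mathbf B(z;cr)}\sum_vG_B(x,v)G_B(y,v)\ge c\max_x\sum_vG_B(x,v)^2.$$

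*Then* (M) *holds.*

PROOF. Start independent walks from $x,y\in\mathbf B(z;cr)$. Let $I$ be the number of pairs of times, before they leave $B$, at which they occupy the same vertex. Let $\Gamma$ be the maximum on the right-hand side. Then $\mathbf E I\ge c\Gamma$. Writing $G=G_B$, the Cauchy–Schwarz inequality gives

$$\mathbf EI^2\le\sum_{u,v}\ \prod_{w=x,y}\big(G(w,u)G(u,v)+G(w,v)G(v,u)\big)\le4\Gamma^2.$$

So $\mathbf P[I>0]\ge c^2/4$. Now apply the Markov property at the exits from many such balls with widely separated radii. □

REMARK. Consider graphs with two-sided sub-Gaussian heat kernel bounds, with volume exponent $d_f$ and walk dimension $d_w$. If $d_f<2d_w$, then both sides of the criterion have order $\ell^{\,2d_w-d_f}$, where $\ell$ is the radius of $B$ in lattice units. This includes $\mathbb Z^2$, $\mathbb Z^3$ and the graphical Sierpinski carpets of [2] with spectral dimension less than $4$, whether recurrent or transient. On such graphs, LERW converges whenever (C) holds.

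8.3. *Three-manifolds.*

PROOF OF THEOREM 3.2. (i) Let $\delta=1/n$. Take a maximal $\delta$-separated set in a neighborhood of $\overline D$, and fix a large constant $N$. From a point $x\in D$ of this net, first step to the net points within distance $N\delta$, with probabilities proportional to the volumes of their Voronoi cells.

Use normal coordinates at $x$, scaled by $N\delta$. The moments of this step up to order $4$ are within $O(1/N+\delta)$ of those of the uniform law on the unit ball. So we may multiply the probabilities by $1$ plus a small quadratic polynomial, and make the moments up to order $2$ agree exactly with those of the uniform law. The resulting probabilities are bounded below. Net points outside $D$ are terminal, and we place those that can be reached at the nearest point of $\partial D$.

For smooth $f$, one step from $x$ changes $f$ on average by

$$(N^2/10)\,\delta^2\Delta_gf(x)+O\big(\delta^3\sup|\nabla^3f|\big),\tag{8.1}$$

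where the supremum is over $\mathbf B(x;N\delta)$. So the chain converges to Brownian motion, up to a time-change [15]. Since $\partial D$ is smooth, (C) follows.

To check (M), fix a vertex $y$ in a compact subset of $D$. Let $t=d(\cdot,y)$, and

$$\varphi_\pm=t^{-1}\pm(\delta^{1/2}t^{-3/2}-t^{-1/2}).$$

For small $t$ we have

$$\Delta_gt^{-1}=O(t^{-1}),\qquad\Delta_gt^{-3/2}\sim\tfrac34t^{-7/2},\qquad\Delta_gt^{-1/2}\sim-\tfrac14t^{-5/2}.$$

By (8.1), there are constants $N'$ and $r_0$ such that, on $N'\delta/2\le t\le r_0$, the function $\varphi_+$ is subharmonic and $\varphi_-$ is superharmonic for the chain. We may also assume that both lie between $1/(2t)$ and $2/t$ there.

Let $s\le r_0/2$. By optional stopping, the probability of reaching $\mathbf B(y;N'\delta)$ before leaving $\mathbf B(y;s)$ is at most $C\delta/t$. It is at least $c\delta/t$ if $N'\delta\le t\le s/8$. From $\mathbf B(y;N'\delta)$, the walk hits $y$ with probability bounded below. It also has a probability bounded below of leaving $\mathbf B(y;s)$ without hitting $y$ again.

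So for a small ball $B=\mathbf B(z;r)$, we have $G_B(x,y)\le C\delta/(d(x,y)\vee\delta)$ for all $x,y$, and $G_B(x,y)\ge c\delta/r$ for $x,y\in\mathbf B(z;r/20)$. Both sides of the criterion in Lemma 8.1 therefore have order $r/\delta$, and (M) follows.

(ii) Since $R_{\tilde g}=u^{-5}(-8\Delta_gu+R_gu)$, the function $u$ is $g$-harmonic. So $\Delta_{\tilde g}f=u^{-5}\Delta_g(uf)$. Thus, up to a time-change, the Brownian motion of $\tilde g$ is the Doob transform by $u$ of the Brownian motion of $g$.

Take the scheme of (i) for $g$. Let $u_n(v)$ be the expected value of $u$ at the end of the walk from $v$. It is harmonic for the chain and lies between two positive constants. By (C), $u_n(x_n)\to u(x)$ whenever $x_n\to x\in D$.

Transform the chain by $u_n$. The law of the new walk from $x_n$ has the bounded density $u(w)/u_n(x_n)$ with respect to the old one, where $w$ is the end point. So the new scheme satisfies (M), and it satisfies (C) with limit the Brownian motion of $\tilde g$. By Theorem 3.1, its loop-erasure converges to $\mathrm{LERW}(D,\tilde g;x)$. Loop-erasure preserves the end point, so the two discrete loop-erasures are related by the same density. Now let $n\to\infty$. □

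QUESTION. Do (C) and (M) imply the convergence of the whole spanning tree, in the topology of [13]?
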